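\documentclass[a4paper]{article}

\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\swapnumbers
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{notation}[theorem]{Notation}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\Der}{\mathbf{D}}
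\newcommand{\Lotimes}{\otimes^{\mathbf{L}}}
\newcommand{\hR}{\widehat{R}}
\newcommand{\hS}{\widehat{S}}
\newcommand{\tR}{\widetilde{R}}
\newcommand{\tD}{\widetilde{D}}
\DeclareMathOperator{\lcm}{lcm}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\res}{res}

\begin{document}

\title{Finite extensions, products of free groups,\\ and the Atiyah conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
It is not known whether the strong Atiyah conjecture passes from a
torsion-free group $H$ to its finite extensions. Linnell and Schick proved
that it does if $H$ has a finite classifying space, is cohomologically
complete, and has enough torsion-free elementary amenable quotients.

We replace the elementary amenable groups in their theorem by the class
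$\cE$ of all groups built from finite groups and free groups by subgroups,
extensions and directed unions. If $H$ itself lies in $\cE$, all other
hypotheses can be dropped. In particular, the conjecture holds for all
virtually poly-free groups, and for all virtually special groups without
any compactness assumption. Moreover, every crossed product of a skew field
with a torsion-free group in $\cE$ embeds into a skew field.

The main step is an analogue of Moody's induction theorem for groups which
virtually embed into a product of free groups. It rests on a canonical
t-structure with Noetherian heart on the perfect complexes over the group
ring of such a product, although this ring is not even coherent.
\end{abstract}

\tableofcontents

\section{Introduction}

The $L^2$-Betti numbers go back to Atiyah \cite{Atiyah}. For a finite
complex they are von Neumann dimensions of kernels of matrices over the
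group ring of the fundamental group, and a priori they are just
non-negative real numbers. The Atiyah conjecture says that their
denominators are controlled by torsion. For a torsion-free group it implies
that the group ring has no zero divisors. We use the following formulation.

\begin{definition}
Let $K\subset\C$ be a subfield closed under complex conjugation. Let $G$ be
a group for which $\lcm(G)$, the least common multiple of the orders of its
finite subgroups, is finite. Then $G$ fulfills the \emph{strong Atiyah
conjecture over $K$} if
\[
 \lcm(G)\cdot\dim_G(\ker A)\in\Z\qquad\text{for all }A\in M_n(KG),
\]
where $A$ acts on $l^2(G)^n$. For any group $G$ we write $DG$ for the
division closure of $KG$ in the algebra of operators affiliated to the
group von Neumann algebra.
\end{definition}

Suppose that a torsion-free subgroup $H\le G$ of index $m$ fulfills the
conjecture. Then all dimensions over $G$ lie in $\frac1m\Z$. The problem is
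to remove those denominators which do not come from finite subgroups of
$G$. Whether this is always possible is open; see \cite{FN} for a recent
account.

Linnell \cite{Lin93} showed that, for an extension with elementary amenable
quotient, it suffices to check the conjecture on the inverse images of
finite subgroups. Linnell and Schick \cite[Theorem 4.60]{LS} gave
cohomological conditions on $H$ which provide elementary amenable quotients
with no more torsion than $G$, and thus settled the case of the braid
groups. Their method was applied to right-angled Artin and Coxeter groups
in \cite{LOS}. Versions of it cover virtually \emph{cocompact} special
groups \cite{Schreve}, their crossed products \cite{FSP}, and all Coxeter
groups \cite[Corollary A.4]{HMV}. In another direction, Jaikin-Zapirain and
L\'opez-\'Alvarez \cite{JL} proved the conjecture for locally indicable
groups, and S\'anchez-Peralta \cite{SP} proved it for virtually locally
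indicable groups built from finite groups by iterated graphs of groups. The
latter result needs splittings of $G$ itself, and a splitting of $H$ need
not extend to $G$.

We show that free groups can be admitted as building blocks of the
quotient, with no compatibility condition at all.

\begin{definition}
Let $\cE$ be the smallest class of groups which contains all finite groups
and all free groups, and which is closed under subgroups, extensions and
directed unions.
\end{definition}

This class contains the elementary amenable groups \cite{Chou}, Linnell's
class from \cite{Lin93}, and the virtually poly-free groups. Our main
result is the following.

\begin{theorem}\label{thm:main}
Let $H$ be a torsion-free group which fulfills the strong Atiyah conjecture
over $K$, and let $G$ be a finite extension of $H$. Let $\pi\colon G\to Q$
be a homomorphism with $Q\in\cE$, and put $G_E:=\pi^{-1}(E)$ for $E\le Q$.
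Then
\[
 \bigoplus_{E\le Q\text{ finite}}K_0(DG_E)\longrightarrow K_0(DG)
\]
is surjective. In particular, if $L$ is an integer such that
$L\cdot\dim_{G_E}(\ker A)\in\Z$ for all finite $E$ and all
$A\in M_n(KG_E)$, then $L\cdot\dim_G(\ker A)\in\Z$ for all $A\in M_n(KG)$.
\end{theorem}

The first consequence contains the assertion on the Atiyah conjecture in
\cite[Theorem 4.60]{LS}. Recall that $H$ is \emph{cohomologically complete}
if $H^*(\hat H^p,\Z/p)\to H^*(H,\Z/p)$ is bijective for every prime $p$,
where $\hat H^p$ is the pro-$p$ completion.

\begin{theorem}\label{thm:LS}
Assume that $H$ has a finite classifying space, is cohomologically
complete, and fulfills the strong Atiyah conjecture over $K$. Assume that
every projection of $H$ onto a finite group of prime power order factors
through a torsion-free quotient in $\cE$. Then every finite extension of
$H$ fulfills the strong Atiyah conjecture over $K$.
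\end{theorem}

If $H$ itself belongs to $\cE$, we need neither finiteness conditions nor
cohomological or residual properties.

\begin{theorem}\label{thm:E}
Every virtually torsion-free group in $\cE$ fulfills the strong Atiyah
conjecture over $\C$. This applies in particular to every virtually
poly-free group, and to every group which virtually embeds into a
right-angled Artin group.
\end{theorem}

There is also a purely algebraic result, valid in every characteristic. It
confirms a conjecture recorded in \cite[Section 1]{FSP} for the class
$\cE$. Linnell skew fields are recalled in Definition \ref{def:linnell}.
Some assumption on the group is necessary here, since the zero divisor
conjecture fails in positive characteristic \cite{OAI,Ivanov}.

\begin{theorem}\label{thm:skew}
Let $G\in\cE$ be torsion-free and let $k$ be a skew field. Then every
crossed product $k*G$ embeds into a Linnell skew field, which is unique up
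to isomorphism over $k*G$.
\end{theorem}

The overall strategy is that of \cite{KLM,Lin93}: prove an induction
theorem for one basic type of quotient, and iterate. There the basic
quotients are virtually abelian, and the induction theorem is Moody's
\cite{Moody}. Ours are the wreath products $F^d\rtimes\Sigma_d$, with $F$
free and $\Sigma_d$ the symmetric group. One would like to lift a module
over the ring of fractions to a module with a finite projective resolution
over the group ring, and then use the Farrell--Jones conjecture. The
obstacle is that the group ring of $F\times F$ is not coherent.

We therefore replace the category of modules by the heart of another
t-structure. A complex is declared to lie in non-positive degrees if, for
every subproduct of $F^d$ including the trivial one, its $L^2$-homology
lies in non-positive degrees. This condition is symmetric in the factors.
In Section \ref{sec:t} we show, one factor at a time, that it defines a
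bounded t-structure on perfect complexes. The symmetry allows us to use it
for the wreath product in Section \ref{sec:ext}. Applications follow in
Section \ref{sec:ex}.

Several ingredients have precedents. For $d=1$, the torsion pair we use
comes from Cohn's theory of positive and negative modules over free ideal
rings \cite{Cohn}. Lemma \ref{lem:coherent} is a categorical form of
Waldhausen's coherence theorem \cite{Wald}, and Lemma \ref{lem:series}(2)
reflects a theorem of Lewin \cite{Lewin}. Bounded t-structures remove
$K$-theoretic obstructions in \cite{AGH}, and Noetherian ones are extended
along polynomial variables in \cite{Pol}. Carrying wreath products through
an induction is a standard device for the Farrell--Jones conjecture; see
\cite{BLRR}.

\begin{remark}
We do not prove that the conjecture passes to all finite extensions. Our
methods also leave this open for arbitrary locally indicable or residually
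torsion-free nilpotent $H$, because the induction has to terminate.
\end{remark}

\section{Known results about the Atiyah conjecture and skew fields}

\begin{notation}
Modules are left modules unless stated otherwise. We fix a free group $F$
of rank two with a bi-invariant total order, and put
$W_d:=F^d\rtimes\Sigma_d$, where $\Sigma_d$ permutes the factors. If $H$ is
bi-ordered and $k$ is a skew field, the formal series over $k*H$ with
well-ordered support form the \emph{Malcev--Neumann skew field}
\cite{Neumann}.
\end{notation}

\begin{definition}\label{def:linnell}
Let $k$ be a skew field, and let $D$ be a skew field which contains $k*H$
and is generated by it. For $U\le H$ let $D_U$ be the division closure of
$k*U$ in $D$. We call $D$ a \emph{Linnell skew field} for $k*H$ if, for
every $U$, representatives of distinct cosets $Uh$ are left linearly
independent over $D_U$.
\end{definition}

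The name is taken from \cite{FSP}; in \cite{LS} this property is called
Hughes freeness. If $N$ is normal in $H$, then $D_N$ and $k*H$ generate a
crossed product $D_N*(H/N)$, and $D$ is a Linnell skew field for it. If
$H/N$ is finite, this crossed product is a finite dimensional domain over
$D_N$, and hence equals $D$.

\begin{proposition}\label{prop:known}
\begin{enumerate}
\item[\textup{(1)}] If $H$ is locally indicable, any two Linnell skew
fields for $k*H$ are isomorphic over $k*H$, by a unique isomorphism
\textup{\cite{Hughes}}. If $H$ is bi-ordered, the division closure of $k*H$
in the Malcev--Neumann skew field is a Linnell skew field.
\item[\textup{(2)}] A torsion-free group $H$ fulfills the strong Atiyah
conjecture over $K$ if and only if $DH$ is a skew field. Then $DH$ is a
Linnell skew field for $KH$, and the division closure of $KU$ is $DU$
\textup{\cite{Lin93,Lin98}}.
\item[\textup{(3)}] If such an $H$ is normal of finite index in $G$, then
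$DG=DH*(G/H)$ is semi-simple Artinian. The $G$-dimension defines a
homomorphism $K_0(DG)\to\Q$, compatible with induction from subgroups. Its
image lies in $\frac1L\Z$ if and only if $L\cdot\dim_G(\ker A)\in\Z$ for
all $A\in M_n(KG)$. See \textup{\cite[Lemma 9.4]{Lin98}} and
\textup{\cite[Proposition 2.2]{LS}}.
\item[\textup{(4)}] If $N$ is torsion-free and fulfills the strong Atiyah
conjecture over $K$, and $X/N$ is locally indicable, then $X$ fulfills the
conjecture over $K$ \textup{\cite[Proposition 6.5]{JL}}.
\end{enumerate}
\end{proposition}

We write $\Der(R)$ for the derived $\infty$-category of a ring $R$, and
$\Perf(R)$ for its subcategory of perfect complexes. Indexing is
homological, so a t-structure satisfies $\Hom(\Der_{\ge1},\Der_{\le0})=0$
and is determined by $\Der_{\le0}$. A functor preserves $\Der_{\ge0}$ if
its right adjoint preserves $\Der_{\le0}$.

A bounded t-structure on $\Perf(R)$ has an \emph{extension} to $\Der(R)$,
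each half of which consists of the filtered colimits of the corresponding
perfect complexes \cite[Proposition 2.13]{AGH}. The new heart is the
ind-completion of the old one. So if the old heart is Noetherian, the new
one is a locally Noetherian Grothendieck category, whose Noetherian objects
are the perfect ones.

\begin{lemma}\label{lem:lift}
Let $\tR=R*\Gamma$ be a crossed product. Let $\Der(R)$ carry the extension
of a bounded t-structure on $\Perf(R)$, and assume that $\Der(R)_{\le0}$ is
preserved by the equivalences $R\bar\gamma\otimes_R-$, $\gamma\in\Gamma$.
Then $\Der(\tR)$ has a t-structure for which induction and restriction are
t-exact, and restriction detects both halves. Its heart is a Grothendieck
category.
\end{lemma}

\begin{proof}
Take the t-structure generated by the compact objects $\ind X$ with
$X\in\Perf(R)_{\ge0}$; see \cite[1.4.4.11 and 1.3.5.23]{Lurie} for its
existence and for the statement on the heart. By adjunction, $Y$ lies in
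degrees $\le0$ if and only if $\res Y$ does. The functor
$\res\ind=\bigoplus_\gamma R\bar\gamma\otimes_R-$ is t-exact. As $\res$
preserves colimits, it is therefore t-exact. It kills no non-zero object,
so it detects both halves. Hence $\ind$ is t-exact as well.
\end{proof}

\section{Perfect complexes and products of free groups}\label{sec:t}

\subsection{Graded skew fields and their completions}

\begin{definition}
A \emph{$d$-graded skew field} is a non-zero ring
$R=\bigoplus_{g\in F^d}R_g$, graded by $F^d$, in which all non-zero
homogeneous elements are invertible. Equivalently, $R$ is a crossed product
of a skew field with a subgroup of $F^d$.
\end{definition}

Every graded module over such a ring has a homogeneous basis. We shall use
the following consequence. Let $V$ and $W$ be graded right and left
$R$-modules, with jointly injective families of graded maps $V\to V_i$ and
$W\to W_j$. Since $W$ and the $V_i$ are free,
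\begin{equation}\label{eq:coeff}
 V\otimes_RW\longrightarrow\prod_{i,j}V_i\otimes_RW_j
 \quad\text{is injective.}
\end{equation}

\begin{notation}\label{not:hat}
Let $d\ge1$. For $f\in F$ put $R_{(f)}:=\bigoplus_{g\in F^{d-1}}R_{(g,f)}$.
Then $R^\circ:=R_{(1)}$ is a $(d-1)$-graded skew field, the set
$\Phi:=\{f\mid R_{(f)}\neq0\}$ is a free group, and $R=R^\circ*\Phi$. Choose
a basis of $\Phi$, and let $I$ be the sum of the $R^\circ$-bimodules
$R_{(x)}$ over this basis.

For $g\in F^{d-1}$ let $\hR_g$ consist of the series $\sum_fr_f$ with
$r_f\in R_{(g,f)}$ and with well-ordered support in $F$. By
\cite{Neumann}, $\hR:=\bigoplus_g\hR_g$ is a $(d-1)$-graded skew field
containing $R$. In the same way, a graded $(R,S)$-bimodule $B$ gives a
graded $(\hR,\hS)$-bimodule $\widehat B$. The construction of $\hR$ makes
sense with any bi-ordered group in place of the last factor $F$.
\end{notation}

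There is an exact sequence of bimodules
\begin{equation}\label{eq:tree}
 0\to R\otimes_{R^\circ}I\otimes_{R^\circ}R\xrightarrow{\ \partial\ }
 R\otimes_{R^\circ}R\to R\to0,
\end{equation}
where $\partial(a\otimes u\otimes b)=au\otimes b-a\otimes ub$. Indeed, in
total degree $h\in\Phi$ this is the augmented chain complex of the Cayley
tree of $\Phi$ with coefficients in $R_{(h)}$. Thus every $Y\in\Der(R)$
lies in a natural triangle
\begin{equation}\label{eq:triangle}
 R\otimes_{R^\circ}I\otimes_{R^\circ}Y\to R\otimes_{R^\circ}Y\to Y.
\end{equation}

\begin{lemma}\label{lem:series}
\begin{enumerate}
\item[\textup{(1)}] For every graded $(R,S)$-bimodule $B$, the map
$\hR\otimes_RB\to\widehat B$ is injective.
\item[\textup{(2)}] $\Tor^R_n(\hR,\hR)=0$ for $n>0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $(b_j)$ be a homogeneous left $R$-basis of $B$. Each coefficient of
a finite sum $\sum_ja_jb_j$, $a_j\in\hR$, has the form $\sum_jr_jb_j$, where
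$r_j$ is a coefficient of $a_j$. Every coefficient of every $a_j$ occurs in
this way. So the sum vanishes only if all $a_j$ do.

(2) By \eqref{eq:tree}, we have to show that
$\hR\otimes_{R^\circ}I\otimes_{R^\circ}\hR\to\hR\otimes_{R^\circ}\hR$ is
injective. For $h\in\Phi$, send $a\otimes b$ to
$\sum_{ff'=h}a_f\otimes b_{f'}$, and send $a\otimes u\otimes b$ with
$u\in R_{(x)}$ to $\sum_{fxf'=h}a_f\otimes u\otimes b_{f'}$. These sums are
finite, because the supports are well-ordered. We obtain chain maps to the
two-term complex $\partial$ of \eqref{eq:tree}. They are jointly injective
by \eqref{eq:coeff}, and $\partial$ is injective.
\end{proof}

\subsection{The t-structure}

\begin{definition}
For a $d$-graded skew field $R$ we define $\cV(R)\subset\Der(R)$ by
recursion. If $d=0$, it consists of the complexes without homology in
positive degrees. If $d\ge1$, then $Y\in\cV(R)$ means that
\[
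 Y|_{R^\circ}\in\cV(R^\circ)\qquad\text{and}\qquad
 \hR\Lotimes_RY\in\cV(\hR).
\]
\end{definition}

The class $\cV(R)$ is closed under extensions, the shift $[-1]$, direct
sums and filtered colimits. In particular, it contains the fiber of any map
from an object of $\cV(R)$ to an object of $\cV(R)[1]$.

The definition does not really depend on the order of the factors. For
$\sigma\subset\{1,\dots,d\}$ let $F^\sigma\le F^d$ be the corresponding
subproduct, put $R_\sigma:=\bigoplus_{g\in F^\sigma}R_g$, and let $D_\sigma$
be the Linnell skew field of $R_\sigma$ from Proposition
\ref{prop:known}(1).

\begin{lemma}\label{lem:symmetric}
A complex $Y$ lies in $\cV(R)$ if and only if
$H_n(D_\sigma\Lotimes_{R_\sigma}Y)=0$ for all $n>0$ and all $\sigma$.
\end{lemma}

\begin{proof}
We may replace $D_\sigma$ by the larger Malcev--Neumann skew field
$L_\sigma$ of $R_\sigma$ for the lexicographic order. If $d\notin\sigma$,
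then $R_\sigma=(R^\circ)_\sigma$. If $\sigma=\tau\sqcup\{d\}$, then
$L_\sigma$ is also the Malcev--Neumann skew field of $(\hR)_\tau$.
Moreover $\hR=(\hR)_\tau\otimes_{R_\sigma}R$, since a homogeneous basis of
$R$ over $R_\sigma$ is also a basis of $\hR$ over $(\hR)_\tau$. Hence
\[
 L_\sigma\Lotimes_{(\hR)_\tau}(\hR\Lotimes_RY)
 \simeq L_\sigma\Lotimes_{R_\sigma}Y,
\]
and the lemma follows by induction on $d$.
\end{proof}

The next theorem is the main technical result of the paper.

\begin{theorem}\label{thm:t}
Let $R$ be a $d$-graded skew field, with Linnell skew field $D$.
\begin{enumerate}
\item[\textup{(1)}] There is a bounded t-structure on $\Perf(R)$ with
Noetherian heart $\cB(R)$, whose extension satisfies
$\Der(R)_{\le0}=\cV(R)$.
\item[\textup{(2)}] The functor $D\Lotimes_R-$ is t-exact with respect to
this t-structure and the standard one on $\Der(D)$.
\end{enumerate}
\end{theorem}

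We write $\cH(R)$ for the heart of the extension. The idea of the proof is
as follows. By induction, $R^\circ$ has a Noetherian heart. Adjoining the
free group $\Phi$ gives a heart which is coherent, but not Noetherian. A
single tilt restores the Noetherian property, and the ascending chain
condition needed for this is supplied by the heart of $\hR$. For example,
if $R=\C F$, the tilt moves the trivial module down by one degree, since
its $L^2$-homology lies in degree one.

\subsection{Change of rings}

\begin{lemma}\label{lem:bimodule}
Let $R$ and $S$ be $d$-graded skew fields, and let $B$ be a graded
$(R,S)$-bimodule. Then $B\otimes_S-$ maps $\cV(S)$ into $\cV(R)$.
\end{lemma}

\begin{proof}
This is clear for $d=0$. Let $d\ge1$ and $Y\in\cV(S)$. As an
$(R^\circ,S)$-bimodule, $B$ is a direct sum of bimodules
$B_{(f)}\otimes_{S^\circ}S$. So the restriction of $B\otimes_SY$ to
$R^\circ$ is a direct sum of complexes $B_{(f)}\otimes_{S^\circ}Y$, and it
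lies in $\cV(R^\circ)$ by induction.

Lemma \ref{lem:series}(1) gives an exact sequence
$0\to\hR\otimes_RB\to\widehat B\to C\to0$ of $(\hR,S)$-bimodules graded by
$F^{d-1}$. Hence there is a triangle
\[
 \hR\Lotimes_R(B\otimes_SY)\to
 \widehat B\otimes_{\hS}(\hS\Lotimes_SY)\to C\Lotimes_SY.
\]
The middle term lies in $\cV(\hR)$ by induction. By \eqref{eq:triangle},
the last term is the cone of a map
$C\otimes_{S^\circ}I\otimes_{S^\circ}Y\to C\otimes_{S^\circ}Y$, with $I$
formed for $S$. Again by induction, both of these complexes lie in
$\cV(\hR)$, so the cone lies in $\cV(\hR)[1]$. Thus the first term lies in
$\cV(\hR)$.
\end{proof}

\begin{lemma}\label{lem:restrict}
Restriction along $R\subset\hR$ maps $\cV(\hR)$ into $\cV(R)$.
\end{lemma}

\begin{proof}
Let $Y\in\cV(\hR)$. Then $Y|_{R^\circ}=\hR\otimes_{\hR}Y$, and
$\hR\Lotimes_RY\simeq(\hR\otimes_R\hR)\otimes_{\hR}Y$ by Lemma
\ref{lem:series}(2). Apply Lemma \ref{lem:bimodule} to the graded
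$(R^\circ,\hR)$-bimodule $\hR$ and to the graded $(\hR,\hR)$-bimodule
$\hR\otimes_R\hR$.
\end{proof}

For $d=0$, Theorem \ref{thm:t} is trivial. \emph{For the rest of this
section, let $d\ge1$, assume the theorem for all $(d-1)$-graded skew
fields, and let $R$ be $d$-graded.}

\begin{lemma}\label{lem:base}
Let $A\subset A'$ be a graded inclusion of $(d-1)$-graded skew fields. Then
$A'\otimes_A-$ is t-exact. The induced functor $\cH(A)\to\cH(A')$ is exact
and faithful, and it preserves and reflects Noetherian objects.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:bimodule}, the functor and its right adjoint both
preserve $\cV$, which gives t-exactness. Since $A'$ is free over $A$, no
non-zero object is killed. So the functor on hearts is faithful, and it
preserves strict inclusions of subobjects. It also preserves perfect
complexes.
\end{proof}

The following lemma provides an analogue of the content ideal of a
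polynomial. Its proof adjoins independent copies of $\hR$, as in the
construction of canonical bases in model theory.

\begin{lemma}\label{lem:content}
Let $X\in\cB(R^\circ)$, and let $Z$ be a subobject of
$\hR\otimes_{R^\circ}X$ in $\cH(\hR)$. Then there is a smallest subobject
$X_0\subset X$ with $Z\subset\hR\otimes_{R^\circ}X_0$.
\end{lemma}

\begin{proof}
Let $S$ be the group ring over $R$ of $\bigoplus_{j\ge1}\Phi$. It is graded
by $F^{d-1}\times\Psi$, where $\Psi=\bigoplus_{j\ge0}\Phi$ and the
coordinate $j=0$ records the $\Phi$-degree in $R$. Order $\Psi$
lexicographically, beginning with $j=0$, and form the $(d-1)$-graded skew
field $\hS$. For $j\ge1$, let $\Phi_j\le\Psi$ be the diagonal copy of
$\Phi$ in the coordinates $0$ and $j$. The series supported on $\Phi_j$
form a graded subring $\hS_j$, which we identify with $\hR$ over $R^\circ$.

The object $\hS\otimes_{R^\circ}X$ is Noetherian. So its subobjects
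$Z_j:=\hS\otimes_{\hS_j}Z$ satisfy $Z_m\subset Z_1+\dots+Z_{m-1}$ for some
$m\ge2$. Put $B:=\hS_m$. Let $A$ be the ring of series supported on
$\langle\Phi_1,\dots,\Phi_{m-1}\rangle$. This subgroup meets $\Phi_m$
trivially, so by \eqref{eq:coeff} the multiplication
$B\otimes_{R^\circ}A\to\hS$ is injective. In $\cH(A)$ define
\[
 W:=\sum_{j<m}A\otimes_{\hS_j}Z\subset A\otimes_{R^\circ}X,
 \qquad Y:=(A\otimes_{R^\circ}X)/W.
\]
The restriction of $Y$ to $R^\circ$ lies in $\cV(R^\circ)$. Let
$Y_0\in\cH(R^\circ)$ be its homology object in degree zero. The natural map
$X\to Y|_{R^\circ}$ factors through $Y_0$, and we put
$X_0:=\ker(X\to Y_0)$. By adjunction, $A\otimes_{R^\circ}X_0\subset W$.

Regard $Z$ as an object of $\cH(B)$, and consider the maps
\[
 Z\to B\otimes_{R^\circ}X\to B\otimes_{R^\circ}Y_0\to
 B\otimes_{R^\circ}Y\to\hS\otimes_AY
\]
in $\Der(B)$. Their composition is zero, because
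$Z_m\subset\hS\otimes_AW$. The cone of the last map is
$(\hS/(B\otimes_{R^\circ}A))\otimes_AY$. By Lemma \ref{lem:bimodule} it
lies in $\cV(B)$, and so does the cone of the preceding map. Hence these
two maps are injective on $\Hom(Z,-)$. It follows that
$Z\to B\otimes_{R^\circ}Y_0$ is zero, that is,
$Z\subset B\otimes_{R^\circ}X_0$.

Finally, suppose that $Z\subset\hR\otimes_{R^\circ}X_1$ with
$X_1\subset X$. Then
$A\otimes_{R^\circ}X_0\subset W\subset A\otimes_{R^\circ}X_1$, and
$X_0\subset X_1$ by Lemma \ref{lem:base}.
\end{proof}

\subsection{Subobjects of induced objects}

By Lemma \ref{lem:bimodule}, Lemma \ref{lem:lift} applies to
$R=R^\circ*\Phi$. We call the resulting t-structure on $\Der(R)$ the
\emph{auxiliary} one. Let $\cA$ be its heart, let $\pi_n$ be its homology
functors, and write $\ind=R\otimes_{R^\circ}-$. For $X\in\cB(R^\circ)$, the
object $\ind X$ is perfect, and it is finitely presented in $\cA$. These
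objects generate $\cA$.

\begin{lemma}\label{lem:filtration}
Let $X\in\cH(R^\circ)$, and let $J\subset\ind X$ be a subobject in $\cA$.
Then $J$ is the union of a chain $0=J_{-1}\subset J_0\subset
J_1\subset\cdots$ in which $J_n/J_{n-1}\cong\ind Y_n$ for suitable
$Y_n\in\cH(R^\circ)$.
\end{lemma}

\begin{proof}
We may assume that $\Phi\ne1$. Let $T$ be the barycentric subdivision of
the Cayley tree of $\Phi$, with edges of length one. Let $V_n$ be the set
of vertices whose distance from $\Phi\subset T$ is congruent to $n$ modulo
$2$. Write $B_n(v)$ for the ball of radius $n$ about $v$, which is empty
for $n=-1$. For $C\subset T$ define, in $\cH(R^\circ)$,
\[
 J(C):=\res J\cap\bigoplus_{f\in C\cap\Phi}R_{(f)}\otimes_{R^\circ}X.
\]
The action of $R_{(f)}$ maps $J(C)$ onto $J(fC)$. Therefore
$J_n:=\sum_{v\in V_n}J(B_n(v))$ is a subobject of $J$ in $\cA$. These
subobjects increase, and their union is $J$.

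Fix $n\ge0$. Attach to $v\in V_n$ the ball $B_n(v)$, and to $w\in V_{n-1}$
the ball $B_{n-1}(w)$. For any vertex $u$, let $E_u$ be the value of $J$ on
the attached ball. Each edge joins some $v\in V_n$ to some $w\in V_{n-1}$,
and then $E_w\subset E_v$. If $u$ lies on the side of $w$, the ball
attached to $u$ meets $B_n(v)$ inside $B_{n-1}(w)$. Hence $E_v$ meets the
sum of all these $E_u$ exactly in $E_w$.

Adding one leaf at a time, we see that the colimit of the diagram $(E_u)$
over a finite subtree is the sum of the corresponding $E_u$. So the colimit
over $T$ is $J_n$. Dividing by $J_{n-1}=\sum_wE_w$ gives
\[
 \res(J_n/J_{n-1})=\bigoplus_{v\in V_n}
 \Bigl(E_v\Big/\sum_{w\text{ adjacent to }v}E_w\Bigr).
\]
The group $\Phi$ permutes these summands freely. Let $Y_n$ be the sum over
a set of orbit representatives. Then the adjoint map
$\ind Y_n\to J_n/J_{n-1}$ is an isomorphism.
\end{proof}

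\begin{lemma}\label{lem:coherent}
The auxiliary t-structure restricts to a bounded t-structure on $\Perf(R)$.
Its heart is the category $\cA_c$ of finitely presented objects of $\cA$.
\end{lemma}

\begin{proof}
Let $X\in\cB(R^\circ)$, and let $J\subset\ind X$ be finitely generated. In
Lemma \ref{lem:filtration} we then have $J=J_n$ for some $n$. The quotient
$\ind Y_n$ is finitely generated. Writing $Y_n$ as the union of its
Noetherian subobjects, we see that $Y_n$ is Noetherian. So $\ind Y_n$ is
finitely presented, and $J_{n-1}$ is finitely generated. By descending
induction, $J$ is a finite iterated extension of objects induced from
$\cB(R^\circ)$. In particular, $J$ is finitely presented and perfect.

Thus $\cA$ is generated by coherent objects. Consequently $\cA_c$ is closed
under kernels, cokernels and extensions, and all its objects $(\ind X)/J$
are perfect. The complexes which are bounded for the auxiliary t-structure
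and have homology in $\cA_c$ therefore form a thick subcategory of
$\Perf(R)$. It contains $R=\ind R^\circ$, so it is all of $\Perf(R)$.
\end{proof}

\subsection{A torsion pair}

Put $\varphi:=\hR\Lotimes_R-$. By \eqref{eq:triangle}, $\varphi Y$ is the
cone of a natural map
\begin{equation}\label{eq:phi}
 \hR\otimes_{R^\circ}I\otimes_{R^\circ}Y\longrightarrow
 \hR\otimes_{R^\circ}Y.
\end{equation}
For $M\in\cA$, both terms lie in $\cH(\hR)$. So $\varphi M$ has just two
homology objects, the kernel $\varphi_1M$ and the cokernel $\varphi_0M$ of
\eqref{eq:phi}. A short exact sequence in $\cA$ gives a six-term exact
sequence. Define
\[
 \cP:=\{M\in\cA\mid\varphi_1M=0\}.
\]
This class is closed under subobjects, extensions and filtered colimits. It
contains all induced objects, since
$\varphi\ind X=\hR\otimes_{R^\circ}X$.

If $Y$ lies in auxiliary degrees $\le-1$, then $\varphi Y\in\cV(\hR)$ by
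\eqref{eq:phi}. The truncation triangle at degree zero therefore shows that
\begin{equation}\label{eq:V}
 \cV(R)=\{Y\mid Y\text{ lies in auxiliary degrees }\le0
 \text{ and }\pi_0Y\in\cP\}.
\end{equation}

\begin{lemma}\label{lem:fp}
Every finitely generated object of $\cA$ which lies in $\cP$ is finitely
presented.
\end{lemma}

\begin{proof}
Write the object as $(\ind X)/J$ with $X\in\cB(R^\circ)$, and filter $J$ as
in Lemma \ref{lem:filtration}. The objects $(\ind X)/J$ and $J/J_n$ lie in
$\cP$. So we get an increasing chain
\[
 \varphi_0J_0\subset\varphi_0J_1\subset\dots\subset\varphi_0J
 \subset\hR\otimes_{R^\circ}X
\]
with successive quotients $\hR\otimes_{R^\circ}Y_n$. The object on the
right is Noetherian. By Lemma \ref{lem:base}, all $Y_n$ are Noetherian and
almost all are zero. Hence $J$ is finitely generated.
\end{proof}

\begin{lemma}\label{lem:pair}
Let $\cN$ be the class of objects of $\cA_c$ which have no non-zero map to
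an object of $\cP$. Then $(\cN,\cP\cap\cA_c)$ is a torsion pair in $\cA_c$.
\end{lemma}

\begin{proof}
For $M\in\cA_c$, let $M_0$ be the intersection of the kernels of all maps
from $M$ to objects of $\cP$, and put $\bar M:=M/M_0$. Then the maps from
$\bar M$ to objects of $\cP$ have no common kernel. We claim that
$\bar M\in\cP$.

If not, choose a non-zero Noetherian subobject $Z\subset\varphi_1\bar M$.
It is contained in $\hR\otimes_{R^\circ}X$ for some Noetherian
$X\subset I\otimes_{R^\circ}\bar M$. Let $X_0\ne0$ be given by Lemma
\ref{lem:content}. Any map $\bar M\to P$ with $P\in\cP$ sends $Z$ into
$\varphi_1P=0$. By the minimality of $X_0$, it sends $X_0$ to zero in
$I\otimes_{R^\circ}P$. Now $X_0$ has a non-zero component in some summand
$R_{(x)}\otimes_{R^\circ}\bar M$. This gives a non-zero map
$\ind(R_{(x^{-1})}\otimes_{R^\circ}X_0)\to\bar M$ which is killed by every
map to $\cP$, a contradiction.

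By Lemma \ref{lem:fp}, $\bar M$ lies in $\cA_c$, and hence so does $M_0$.
If $M_0/M_1\in\cP$, then $M/M_1\in\cP$, so $M_1=M_0$. Thus $M_0\in\cN$.
\end{proof}

\subsection*{Proof of Theorem \ref{thm:t}}

Tilt the t-structure of Lemma \ref{lem:coherent} at this torsion pair
\cite{HRS}, \cite[Section 1.1]{Pol}. We obtain a bounded t-structure on
$\Perf(R)$. Its objects in degrees $\ge1$ are the $C$ in auxiliary degrees
$\ge0$ with $\pi_0C\in\cN$. By \eqref{eq:V}, its objects in degrees $\le0$
are the perfect complexes in $\cV(R)$. Its heart $\cB(R)$ consists of the
perfect complexes $C$ in auxiliary degrees $0$ and $-1$ with
$\pi_0C\in\cP$ and $\pi_{-1}C\in\cN$.

For the extension we have $\Der(R)_{\le0}\subset\cV(R)$, since $\cV(R)$ is
closed under filtered colimits. Conversely, if $Y\in\cV(R)$ and
$C\in\Perf(R)_{\ge1}$, then $\Hom(C,Y)=\Hom_{\cA}(\pi_0C,\pi_0Y)=0$. Hence
$\Der(R)_{\le0}=\cV(R)$.

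The functor $\varphi$ preserves $\cV$ by definition, and its right adjoint
does so by Lemma \ref{lem:restrict}. So $\varphi$ is t-exact for the new
t-structure. The Linnell skew field of $\hR$ contains $D$, as both lie in
the Malcev--Neumann skew field of $R$ for the lexicographic order. Thus (2)
follows from the inductive hypothesis.

It remains to show that $\cB(R)$ is Noetherian. Let
$C_1\subset C_2\subset\dots\subset C$ be a chain in $\cB(R)$. The chain
$\varphi C_i\subset\varphi C$ in $\cB(\hR)$ becomes stationary. After
omitting finitely many terms and dividing by the first remaining one, we
may assume that $\varphi C_i=0$ for all $i$. In $\cB(R)$, the object
$(\pi_{-1}C_i)[-1]$ is a quotient of $C_i$, so it is also killed by
$\varphi$. Hence $\pi_{-1}C_i\in\cP\cap\cN=0$, and $C_i\in\cA_c$.

The auxiliary homology sequence of $C_i\to C\to C/C_i$ now shows that $C_i$
is a subobject of $\pi_0C$ in $\cA$, with quotient $\pi_0(C/C_i)\in\cP$.
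Let $U\subset\pi_0C$ be the union of these subobjects. Then $\pi_0C/U$ is
finitely generated, and it lies in $\cP$ as a filtered colimit. By Lemma
\ref{lem:fp} it is finitely presented. So $U$ is finitely generated, and
the chain is stationary. \qed

\section{Finite extensions and the Atiyah conjecture}\label{sec:ext}

\subsection{An induction theorem}

Let $Q\le W_d$ and $Q_0:=Q\cap F^d$. Let $\tR=k*Q$ be a crossed product
with a skew field $k$. Then $R:=k*Q_0$ is a $d$-graded skew field. Let $D$
be its Linnell skew field. By uniqueness, conjugation by the homogeneous
units of $\tR$ extends to $D$. So we can form the Artinian ring
$\tD:=D*(Q/Q_0)$, which contains $\tR$.

\begin{theorem}\label{thm:induction}
Assume that $k*E$ is semi-simple for every finite $E\le Q$. Then $\tD$ is
semi-simple, and
\[
 \bigoplus_{E\le Q\text{ finite}}K_0(k*E)\longrightarrow K_0(\tD)
\]
is surjective. If all $k*E$ are skew fields, then so is $\tD$.
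\end{theorem}

We first record what we need about $\tR$ itself.

\begin{lemma}\label{lem:FJ}
Under this assumption, $\tR$ has finite global dimension, and $K_0(\tR)$ is
generated by the images of the groups $K_0(k*E)$.
\end{lemma}

\begin{proof}
The group $W_d$ acts properly and cocompactly on a product of $d$ trees.
Let $C_*$ be the chain complex of the barycentric subdivision of this
product. For an $\tR$-module $M$, the complex $C_*\otimes_{\Z}M$ with the
diagonal action is a resolution of length $d$. Its terms are sums of
modules induced from the rings $k*E$, so they are projective.

Since $W_d$ is a CAT(0)-group, Bartels and Lück \cite[Theorem B]{BL} show
that the $K$-theoretic Farrell--Jones assembly map for its subgroup $Q$ is
bijective in degree zero, with coefficients in any additive category. This
includes crossed products \cite[Section 6]{BR}. For a virtually cyclic
$V\le Q$, the ring $k*V$ is Noetherian, and it has finite global dimension
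by the first paragraph. So its negative $K$-groups vanish. The equivariant
Atiyah--Hirzebruch spectral sequence then shows that $K_0(\tR)$ is
generated by the images of the groups $K_0(k*V)=G_0(k*V)$. By Moody's
theorem \cite{Moody}, each of these is generated by modules induced from
finite subgroups.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:induction}]
Conjugation by a homogeneous unit of $\tR$ permutes the subrings
$R_\sigma$, and it extends to isomorphisms between the skew fields
$D_\sigma$. By Lemma \ref{lem:symmetric} it preserves $\cV(R)$. Hence Lemma
\ref{lem:lift} lifts the t-structure of Theorem \ref{thm:t} to $\Der(\tR)$.
Since $\tD=D\otimes_R\tR$, the functor $\tD\Lotimes_{\tR}-$ becomes
$D\Lotimes_R-$ after restriction. It is therefore t-exact for the standard
t-structure on $\Der(\tD)$.

Let $V$ be a finitely generated $\tD$-module. The rational closure of $\tR$
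in $\tD$ contains $D$, so it equals $\tD$. By Cramer's rule
\cite[Proposition 7.1.3]{Cohn}, every matrix over $\tD$ is stably
associated to a matrix over $\tR$. Thus there is a complex
$C=(\tR^m\to\tR^n)$ in degrees $1$ and $0$ with
$V\cong H_0(\tD\otimes_{\tR}C)$. Let $P$ be the homology object of $C$ in
degree zero for the lifted t-structure. By t-exactness,
\begin{equation}\label{eq:lift}
 \tD\Lotimes_{\tR}P\simeq V.
\end{equation}

We claim that $P$ is perfect. Since $\tR$ is finitely generated free over
$R$, the restriction of $C$ to $R$ is perfect. By Theorem \ref{thm:t}, so
is the restriction of $P$. Hence the ordinary homology of $P$ is bounded,
and its lowest non-zero homology module is finitely generated. We can kill
this module by a map from a shifted finitely generated free $\tR$-module,
and the cone is again perfect over $R$. Repeating this, we represent $P$ by
a bounded below complex of finitely generated free $\tR$-modules. As the
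global dimension is finite, $P$ is perfect.

By \eqref{eq:lift}, $V$ has finite projective dimension. The ring $\tD$ is
self-injective, being a crossed product of a skew field with a finite
group. So $V$ is projective, and $\tD$ is semi-simple. Moreover, $[V]$ is
the image of $[P]\in K_0(\tR)$, and surjectivity follows from Lemma
\ref{lem:FJ}.

If all $k*E$ are skew fields, then $K_0(\tD)$ is generated by $[\tD]$. The
$D$-dimension of every left ideal is then a multiple of $\dim_D\tD$, so
$\tD$ is a skew field.
\end{proof}

\subsection{From wreath products to the class $\cE$}

\begin{lemma}\label{lem:class}
Let $\cC$ be a set of subgroups of a group $G$ which is closed under
directed unions. Call a group $Q$ \emph{admissible} if a subgroup $X\le G$
lies in $\cC$ whenever there is a homomorphism $X\to Q$ under which all
inverse images of finite subgroups lie in $\cC$. If all the groups $W_d$
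are admissible, then so is every group in $\cE$.
\end{lemma}

\begin{proof}
Finite groups are admissible, and admissibility passes to subgroups and
directed unions. Moreover, $Q$ is admissible if it maps to an admissible
group in such a way that the inverse images of finite subgroups are
admissible.

Consider the class of all $Q$ such that $Q^n\rtimes\Sigma_n$ is admissible
for every $n$. It contains the finite groups and $F$, and it is closed
under subgroups and directed unions. So it contains all free groups.

Suppose that $1\to Q_1\to Q\to Q_2\to1$ is exact, with $Q_1$ and $Q_2$ in
this class. The inverse image in $Q^n\rtimes\Sigma_n$ of a finite subgroup
$E\le Q_2^n\rtimes\Sigma_n$ is an extension of $Q_1^n$ by $E$. It embeds
into $Q_1^n\wr E\le Q_1^{n|E|}\rtimes\Sigma_{n|E|}$, so it is admissible.
Hence the class is closed under extensions, and it contains $\cE$.
\end{proof}

\subsection{The main result}

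\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $\cC$ be the set of all $X\le G$ for which the image of $K_0(DX)$ in
$K_0(DG)$ lies in the sum of the images of the groups $K_0(DG_E)$. It
contains the groups $G_E$, and it is closed under subgroups and directed
unions. By Lemma \ref{lem:class}, it suffices to show that $W_d$ is
admissible.

Let $X\le G$ map to $W_d$ with all inverse images of finite subgroups in
$\cC$. Combine this map with the action of $X$ on $G/H$, and put
$m:=[G:H]$. We obtain
\[
 \rho\colon X\to W_d\times\Sigma_m\le W_{d+m}.
\]
The inverse images of finite subgroups under $\rho$ still lie in $\cC$. The
groups $N:=\ker\rho$ and $X_0:=\rho^{-1}(F^{d+m})$ are contained in $H$.

By Proposition \ref{prop:known}(2) and (3), $k:=DN$ is a skew field, and
$k$ and $X$ generate a crossed product $k*\rho(X)$ inside $DX$. The ring
$DX_0$ is a Linnell skew field for $k*\rho(X_0)$, and
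$DX=DX_0*(X/X_0)$. For finite $E\le\rho(X)$, the ring
$k*E=D(\rho^{-1}E)$ is semi-simple. By Theorem \ref{thm:induction},
$K_0(DX)$ is generated by the images of the groups $K_0(D(\rho^{-1}E))$.
Thus $X\in\cC$.

The statement about dimensions follows from Proposition
\ref{prop:known}(3).
\end{proof}

The next proof follows \cite[Lemma 4.59 and Theorem 4.60]{LS}, with Theorem
\ref{thm:main} in place of Linnell's extension theorem.

\begin{proof}[Proof of Theorem \ref{thm:LS}]
Let $G$ be a finite extension of $H$. By \cite[Lemma 2.4]{LS}, it suffices
to treat the inverse images of the Sylow subgroups of $G/H$. So we assume
that $P:=G/H$ is a $p$-group.

Let $\cU$ be the set of normal subgroups $U$ of $G$ such that $U\le H$ and
$H/U$ is a torsion-free group in $\cE$. This set is closed under finite
intersections. Every normal subgroup of $H$ of $p$-power index contains a
member of $\cU$: apply the hypothesis, and intersect the finitely many
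$G$-conjugates.

For $U\in\cU$, the finite subgroups of $G/U$ inject into $P$. Let $a_U$ be
the set of their images. Since $a_{U\cap U'}\subset a_U\cap a_{U'}$ and $P$
is finite, we can choose $U$ with $a_U\subset a_{U'}$ for all $U'\in\cU$.

Let $P_0\in a_U$, with inverse image $G_0\le G$. Then $G_0/V\to P_0$ splits
for every normal subgroup $V$ of $G_0$ of $p$-power index with $V\le H$. By
compactness, $\hat G_0^p\to P_0$ splits. As $H$ is cohomologically complete
and has a finite classifying space, \cite[Theorem 4.27]{LS} says that
$G_0\to P_0$ splits as well. Hence the order of every finite subgroup
$E\le G/U$ divides $\lcm(G)$.

The inverse image of $E$ in $G$ contains $U$ with index $|E|$, so its
dimensions lie in $\frac1{|E|}\Z$. Now apply Theorem \ref{thm:main} with
$Q=G/U$ and $L=\lcm(G)$.
\end{proof}

\section{Extensions of poly-free groups and special groups}\label{sec:ex}

\subsection{The Atiyah conjecture}

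\begin{proof}[Proof of Theorem \ref{thm:E}]
First let $G\in\cE$ be torsion-free. Let $\cC$ be the set of its subgroups
which fulfill the conjecture over $\C$. It is closed under directed unions.
Suppose that $X\to W_d$ has all inverse images of finite subgroups in
$\cC$. Then the kernel lies in $\cC$, and by Proposition
\ref{prop:known}(4) so does the inverse image $X_0$ of $F^d$. Theorem
\ref{thm:main}, with $H=X_0$ and $L=1$, gives $X\in\cC$. By Lemma
\ref{lem:class}, $G$ is admissible. Applying this to the identity map, we
get $G\in\cC$.

If $G\in\cE$ is virtually torsion-free, we can now apply Theorem
\ref{thm:main} with $\pi=\mathrm{id}_G$ and $L=\lcm(G)$.

Poly-free groups are torsion-free and lie in $\cE$. In a right-angled Artin
group, killing one generator is a retraction with free kernel, because the
kernel acts freely on the corresponding Bass--Serre tree. So these groups
are directed unions of poly-free groups.
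\end{proof}

The proof shows that $K_0(DG)$ is generated by modules induced from finite
subgroups of $G$. This refinement is known as the algebraic Atiyah
conjecture; see \cite{SP}.

\begin{corollary}
Let $1\to H\to G\to A\to1$ be exact, with $H\in\cE$ torsion-free, $A$
elementary amenable and $\lcm(G)<\infty$. Then $G$ fulfills the strong
Atiyah conjecture over $\C$.
\end{corollary}

\begin{proof}
By Theorem \ref{thm:E}, the inverse images of the finite subgroups of $A$
fulfill the conjecture. By \cite[Corollary 2.7]{LS}, this suffices.
\end{proof}

\subsection{Embeddings into skew fields}

\begin{proof}[Proof of Theorem \ref{thm:skew}]
Let $\cC$ be the set of all $X\le G$ such that, for every $U\le X$, the
ring $k*U$ has a Linnell skew field $D_U$ which is unique up to
isomorphism. Such isomorphisms are themselves unique, so the $D_U$ form a
direct system. It follows that $\cC$ is closed under directed unions. By
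Lemma \ref{lem:class}, it suffices to show that $W_d$ is admissible.

Let $X\to W_d$ have all inverse images of finite subgroups in $\cC$. This
assumption passes to subgroups of $X$, so we only have to prove existence
and uniqueness for $X$ itself. Let $N$ be the kernel, let $Q:=X/N$, and let
$X_0$ be the inverse image of $F^d$.

By uniqueness, conjugation extends to $D_N$, and we can form
$D_N*Q\supset k*X$. For finite $E\le Q$, the ring $D_N*E$ is the Linnell
skew field of the inverse image of $E$. Let $D$ be the Linnell skew field
of $D_N*(X_0/N)$, realized by Malcev--Neumann series. By Theorem
\ref{thm:induction}, $\tD=D*(X/X_0)$ is a skew field.

To see that $\tD$ is a Linnell skew field for $k*X$, let $U\le X$, and let
$g_1,\dots,g_n$ represent distinct cosets $Ug_j$. The division closure of
$k*U$ is spanned, over that of $k*(U\cap X_0)$, by coset representatives of
$U\cap X_0$ in $U$. Since $\tD$ is graded by $X/X_0$, we may therefore
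assume that $U$ and all $g_j$ lie in $X_0$. Every element of the division
closure of $k*U$ is then a series with terms in $D_{U\cap N}\bar u$,
$u\in U$. Comparing coefficients in a relation $\sum_ja_j\bar g_j=0$, we
obtain relations over $D_{U\cap N}$ between representatives of distinct
cosets of $U\cap N$ in $N$. These are trivial, so all $a_j$ vanish.

Conversely, any Linnell skew field for $k*X$ contains $D_N*Q$. The division
closure of $k*X_0$ in it is a Linnell skew field for $D_N*(X_0/N)$, and so
equals $D$ by Proposition \ref{prop:known}(1). Hence the whole skew field
is $D*(X/X_0)$.
\end{proof}

\subsection{Examples}

\begin{example}
Fundamental groups of special cube complexes embed into right-angled Artin
groups \cite{HW}. So Theorem \ref{thm:E} removes the cocompactness
assumption from Schreve's theorem \cite{Schreve}. It applies to every
subgroup of a virtually special group, for instance to all finite
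extensions of Bestvina--Brady groups, which need not be finitely presented.
\end{example}

\begin{example}
Iterated extensions of free groups and infinite surface groups are
poly-free. Theorem \ref{thm:E} applies to all their finite extensions. In
contrast to the examples of \cite[Section 5]{LS}, the extensions need not
split, and the actions on homology need not be unipotent.

By the Birman exact sequence and the Birman--Hilden theorem \cite{FM}, the
mapping class groups of orientable surfaces of finite type and genus at
most two lie in $\cE$. They are virtually torsion-free, so they fulfill the
strong Atiyah conjecture. In arbitrary genus the conjecture is known for a
subgroup of finite index \cite{FN}.
\end{example}

\begin{example}
Let $\Gamma$ be any group with a subgroup $\Gamma_0$ of index two such that
$\Gamma\setminus\Gamma_0$ contains no involution. Embed $\Gamma$ into
$\Gamma_0\wr\Z/2$ in the usual way. Choose a free group $F'$ which maps
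onto $\Gamma_0$, and let $G$ be the inverse image of $\Gamma$ in
$F'\wr\Z/2$.

A non-trivial torsion element of $G$ would map to an involution in
$\Gamma\setminus\Gamma_0$. So $G$ is a torsion-free finite extension of the
fiber product $F'\times_{\Gamma_0}F'$. The absence of torsion in $G$
reflects a property of the arbitrary group $\Gamma$, about whose finite or
amenable quotients we have assumed nothing. Nevertheless $G\in\cE$, so $G$
fulfills the strong Atiyah conjecture, and its group ring over any field
embeds into a skew field.
\end{example}

\begin{thebibliography}{99}

\bibitem{AGH} B.~Antieau, D.~Gepner and J.~Heller. $K$-theoretic
obstructions to bounded $t$-structures. \emph{Invent. Math.} 216 (2019),
241--300.

\bibitem{Atiyah} M.~F. Atiyah. Elliptic operators, discrete groups and von
Neumann algebras. \emph{Ast\'erisque} 32--33 (1976), 43--72.

\bibitem{BL} A.~Bartels and W.~L\"uck. The Borel conjecture for hyperbolic
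and CAT(0)-groups. \emph{Ann. of Math.} 175 (2012), 631--689.

\bibitem{BLRR} A.~Bartels, W.~L\"uck, H.~Reich and H.~R\"uping. K- and
L-theory of group rings over $GL_n(\Z)$. \emph{Publ. Math. IH\'ES} 119
(2014), 97--125.

\bibitem{BR} A.~Bartels and H.~Reich. Coefficients for the Farrell--Jones
conjecture. \emph{Adv. Math.} 209 (2007), 337--362.

\bibitem{Chou} C.~Chou. Elementary amenable groups. \emph{Illinois J.
Math.} 24 (1980), 396--407.

\bibitem{Cohn} P.~M. Cohn. \emph{Free rings and their relations}. Second
edition, Academic Press, 1985.

\bibitem{FM} B.~Farb and D.~Margalit. \emph{A primer on mapping class
groups}. Princeton University Press, 2012.

\bibitem{FN} S.~P. Fisher and A.~Ng. Outer automorphism groups and the
Atiyah conjecture. arXiv:2606.19606.

\bibitem{FSP} S.~P. Fisher and P.~S\'anchez-Peralta. Division rings for
group algebras of virtually compact special groups and $3$-manifold groups.
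arXiv:2303.08165.

\bibitem{HW} F.~Haglund and D.~T. Wise. Special cube complexes.
\emph{Geom. Funct. Anal.} 17 (2008), 1551--1620.

\bibitem{HRS} D.~Happel, I.~Reiten and S.~O. Smal\o. Tilting in abelian
categories and quasitilted algebras. \emph{Mem. Amer. Math. Soc.} 120
(1996), no.~575.

\bibitem{Hughes} I.~Hughes. Division rings of fractions for group rings.
\emph{Comm. Pure Appl. Math.} 23 (1970), 181--188.

\bibitem{HMV} S.~Hughes, P.~M\"oller and O.~Varghese. Profinite properties
of Coxeter groups. arXiv:2505.08701.

\bibitem{Ivanov} S.~V. Ivanov. Zero divisors in group algebras of
torsion-free groups in odd characteristic. arXiv:2610.17662.

\bibitem{JL} A.~Jaikin-Zapirain and D.~L\'opez-\'Alvarez. The strong Atiyah
and L\"uck approximation conjectures for one-relator groups. \emph{Math.
Ann.} 376 (2020), 1741--1793.

\bibitem{KLM} P.~H. Kropholler, P.~A. Linnell and J.~A. Moody. Applications
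of a new $K$-theoretic theorem to soluble group rings. \emph{Proc. Amer.
Math. Soc.} 104 (1988), 675--684.

\bibitem{Lewin} J.~Lewin. Fields of fractions for group algebras of free
groups. \emph{Trans. Amer. Math. Soc.} 192 (1974), 339--346.

\bibitem{Lin93} P.~A. Linnell. Division rings and group von Neumann
algebras. \emph{Forum Math.} 5 (1993), 561--576.

\bibitem{Lin98} P.~A. Linnell. Analytic versions of the zero divisor
conjecture. In \emph{Geometry and cohomology in group theory (Durham,
1994)}, 209--248. Cambridge University Press, 1998.

\bibitem{LOS} P.~Linnell, B.~Okun and T.~Schick. The strong Atiyah
conjecture for right-angled Artin and Coxeter groups. \emph{Geom. Dedicata}
158 (2012), 261--266.

\bibitem{LS} P.~Linnell and T.~Schick. Finite group extensions and the
Atiyah conjecture. \emph{J. Amer. Math. Soc.} 20 (2007), 1003--1051.

\bibitem{Lurie} J.~Lurie. \emph{Higher algebra}. 2017.

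\bibitem{Moody} J.~A. Moody. Brauer induction for $G_0$ of certain infinite
groups. \emph{J. Algebra} 122 (1989), 1--14.

\bibitem{Neumann} B.~H. Neumann. On ordered division rings. \emph{Trans.
Amer. Math. Soc.} 66 (1949), 202--252.

\bibitem{OAI} OpenAI. A torsion-free group algebra with zero divisors.
Preprint, 2026, \texttt{github.com/openai/math}.

\bibitem{Pol} A.~Polishchuk. Constant families of $t$-structures on derived
categories of coherent sheaves. \emph{Mosc. Math. J.} 7 (2007), 109--134.

\bibitem{SP} P.~S\'anchez-Peralta. Universal localizations, Atiyah
conjectures and graphs of groups. arXiv:2409.12268.

\bibitem{Schreve} K.~Schreve. The strong Atiyah conjecture for virtually
cocompact special groups. \emph{Math. Ann.} 359 (2014), 629--636.

\bibitem{Wald} F.~Waldhausen. Algebraic $K$-theory of generalized free
products. \emph{Ann. of Math.} 108 (1978), 135--256.

\end{thebibliography}

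\end{document}
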